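\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}

\title{Existence of detached bow shocks in hypersonic ideal-gas flow}
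\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady axisymmetric solutions of the full Euler equations past a prescribed blunt body. Our main result is that, for large or infinite Mach number and adiabatic index near one, there is a flow with a detached bow shock, a stagnation point, and a subsonic pocket closed by a smooth sonic line. It applies to convex analytic noses satisfying an explicit acceleration condition, among them the sphere and all ellipsoids and paraboloids of revolution. The flow is constructed on any compact part of the forebody on which the Newton--Busemann pressure is positive. Like Humpherys, Lyng, and Zumbrun, we rescale so that the problems form a compact family containing the limit of infinite shock strength. Uniform bounds come from the observation that the equations, although of mixed type, are elliptic on a suitable complex contour surrounding the subsonic interval. We also obtain the Newton--Busemann pressure law and the classical stand-off formula, with error estimates.
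\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A body with a rounded nose, placed in a supersonic stream, is preceded by a curved shock that does not touch it. Behind the shock the gas is subsonic near the axis, comes to rest at the nose, and accelerates back through the speed of sound. The \emph{blunt-body problem} asks for a solution with this structure, for a given body and a given stream, of the steady Euler equations
\begin{equation}\label{euler}
\operatorname{div}(\mathbf u/\tau)=0,\qquad
\mathbf u\cdot\nabla\mathbf u+\tau\nabla p=0,\qquad
\mathbf u\cdot\nabla(p\tau^\gamma)=0 .
\end{equation}
Here $\mathbf u$ is velocity, $\tau$ specific volume, $p$ pressure, and $\gamma>1$ the adiabatic index. The problem combines a free boundary, a change of type along an unknown curve, vorticity generated at the shock, and a stagnation point. See \cite{CF,HP} for background, and \cite{ChF} for a survey of the mathematical theory of transonic shocks.

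The flow has been computed since the 1950s, at first by prescribing the shock and solving for the body \cite{GL,VD}. For thin shock layers there is also a formal asymptotic theory, due to Chester, Freeman, Hayes, and others \cite{Ch,Fr,HP}, whose first term is the Newton--Busemann pressure law.

Rigorous results have concerned neighboring problems. These include attached shocks \cite{EL,ChF}, smooth accelerating transonic flows in nozzles \cite{Ku,WX}, and measure solutions of the limiting hypersonic equations \cite{QY}. The closest is the theorem of Bae and Xiang \cite{BX}, who construct detached shocks ahead of a blunted wedge at large Mach number. Their flow is planar and irrotational. It is subsonic everywhere behind the shock and tends to the strong oblique shock at infinity, so it has no sonic line. We know of no existence theorem for a transonic bow shock flow past a prescribed body.

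Our purpose is to prove one. Let $x$ be the axial coordinate, $r$ the distance from the axis, and $\sigma=r^2$. The body is $\{x\ge B(\sigma)\}$, with nose radius $R=1/(2B'(0))$. The incoming stream has $\tau=1$, unit velocity in the direction of increasing $x$, and pressure $p_\infty=1/(\gamma M^2)$, where $1<M\le\infty$. Set
\begin{equation}\label{pb}
\begin{gathered}
w_0=\frac{4B'^2}{1+4\sigma B'^2},\qquad \omega_0=\sigma w_0,\\
p_b=1-\omega_0-(\sqrt{\omega_0})'\int_0^\sigma\sqrt{\omega_0(s)}\,ds,\qquad \mu=-2\log p_b .
\end{gathered}
\end{equation}
Thus $\sqrt{\omega_0}$ is the sine of the angle between the normal and the axis, and $p_b$ is the Newton--Busemann pressure. The function $\mu$ will be the limiting square of the Mach number on the body. We assume, for some $\sigma_1>0$:
\begin{itemize}
\item[(H0)] $B$ is real analytic near $[0,\sigma_1]$, with $B'>0$ and $\omega_0'\ge0$ on $[0,\sigma_1]$.
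\item[(H1)] $p_b>0$ on $[0,\sigma_1]$, and $\mu(\sigma_1)>1$.
\item[(H2)] $\sigma\mu'>\mu(1-\mu)/(3-\mu)$ wherever $0<\mu\le1$.
\end{itemize}
We have $\mu(0)=0$ and $\mu'(0)=\frac83w_0(0)$. By (H2), $\mu=1$ at exactly one point $\sigma_*\in(0,\sigma_1)$, and $\mu'>0$ on $[0,\sigma_*]$. The small parameter is the specific volume behind a normal shock,
\[
\eps=\frac{\gamma-1+2M^{-2}}{\gamma+1}.
\]

\begin{theorem}\label{main}
Assume {\rm(H0)--(H2)}. There is $\eps_0>0$ such that, whenever $\gamma>1$, $1<M\le\infty$, and $\eps\le\eps_0$, there exist an analytic function $S<B$ on $[0,\sigma_1]$ and an axisymmetric $C^\infty$ solution of \eqref{euler}, with $p,\tau>0$, in the closed layer
\[
\{S(r^2)\le x\le B(r^2),\ r^2\le\sigma_1\}.
\]
The flow is tangent to the body. It is joined to the incoming stream by a compressive shock on $x=S(r^2)$ satisfying the Rankine--Hugoniot conditions. Moreover:
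\begin{itemize}
\item[(i)] The nose is the only stagnation point. In a meridian half-plane the sonic set is one smooth curve, meeting the shock at $\sigma=\eps R^2+O(\eps^2)$ and the body at $\sigma=\sigma_*+O(\eps)$. The flow is subsonic between this curve and the axis, and supersonic beyond it.
\item[(ii)] On the body, $p=p_b+O(\eps)$. The stand-off distance is
\[
B(0)-S(0)=\eps R\big(1-\sqrt{8\eps/3}+O(\eps)\big).
\]
\item[(iii)] The solution depends continuously on $(\gamma,M^{-1})$. In particular, it converges as $M\to\infty$ to the solution for $M=\infty$.
\end{itemize}
The constants depend only on $B$ and $\sigma_1$.
\end{theorem}

\begin{corollary}\label{conics}
Theorem \ref{main} applies to every ellipsoid and paraboloid of revolution about the flow axis, with any $\sigma_1>\sigma_*$ preceding the first zero of $p_b$. For a sphere it gives the flow up to any angle less than $60^\circ$ from the nose, and the sonic point on the body tends to about $32.9^\circ$. For a paraboloid it gives the flow over any finite length.
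\end{corollary}

\subsection{Discussion and open problems}
We include infinite Mach number as in the study of viscous shock layers by Humpherys, Lyng, and Zumbrun \cite{HLZ}; see \cite{Hu} for a recent analytical sequel. They rescale so that infinite shock strength becomes an ordinary parameter value, at which the upstream internal energy vanishes. They adjoin that value to obtain a compact family, and they complement regular perturbation with a uniform high-frequency bound. Our $\eps$ is their $v_+$ at the normal shock. They remark that $\gamma\to1$ is accessible only jointly with the strong-shock limit, and this corner of their parameter set is the one we use. We rely on none of their theorems.

After rescaling, the shock layer is an explicit perturbation of the Newton--Busemann solution, with a loss of derivatives. The main work is therefore again a uniform bound at high frequencies. For this we seek solutions holomorphic in $\sigma$ on a domain $\Omega$ containing $[0,\sigma_1]$. For a well-chosen $\Omega$, the linearized equations restricted to $\partial\Omega$ form an elliptic system with a coercive energy. No condition is imposed on the sonic line or downstream; holomorphy takes the place of both.

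Several ingredients have precedents. Stream-function coordinates and the slow sublayer next to the body are standard in the formal theory \cite{Ch,Fr,HP}. Garabedian and Lieberstein \cite{GL} complexified the inverse problem to make an elliptic Cauchy problem hyperbolic. We go in the opposite direction, in the spirit of complex scaling \cite{AC}. Condition (H2) plays the role of the acceleration condition in Kuz'min's theory \cite{Ku}.

The theorem does not settle the blunt-body problem in general. The constant $\eps_0$ is not computed, so we make no claim for $\gamma=7/5$. The body must be analytic. We construct the whole subsonic and transonic region and the supersonic flow along the forebody, but not the flow past a zero of $p_b$ or in the wake. Uniqueness is obtained only within a small ball of holomorphic solutions. Planar bodies and stability in time are not treated.

\subsection{Plan of the paper}
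In Section \ref{prelim} we rescale the equations and describe the limiting layer. In Section \ref{approx} we construct an approximate solution. In Section \ref{contour} we choose the contour and transform the equations. Section \ref{bounds} contains the uniform linear estimate, and Section \ref{exist} the construction of the exact solution. The sonic line is located in Appendix \ref{mach}, and Corollary \ref{conics} is proved in Appendix \ref{examples}.

\section{Preliminaries}\label{prelim}

\subsection{Rankine--Hugoniot conditions}
Let $\kappa=2M^{-2}/(\gamma-1+2M^{-2})$. Then
\[
\gamma=\frac{1+(1-\kappa)\eps}{1-(1-\kappa)\eps},\qquad
p_\infty=\frac{\kappa\eps}{1+(1-\kappa)\eps}.
\]
We work on the compact set $(\eps,\kappa)\in[0,\eps_0]\times[0,1]$, in which $\kappa=0$ is infinite Mach number. All constants are uniform in $\kappa$ and in small $\eps>0$.

Write $(u,v)$ for the axial and radial velocity. At a point of the shock with $S'=m$, put $J^2=1+4\sigma m^2$ and $\omega=1-J^{-2}$. The Rankine--Hugoniot conditions give the downstream state
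\begin{equation}\label{RH}
\begin{aligned}
\tau_s&=\eps\Big(1-\kappa+\frac{\kappa}{1-\omega}\Big),&
p_s&=p_\infty+(1-\omega)(1-\tau_s),\\
u_s&=1+p_\infty-p_s,& v_s&=2rm(1-\tau_s)/J^2 .
\end{aligned}
\end{equation}
Entropy and the Bernoulli function are constant along the streamline through this point. So on it $\tau=\eps T(p,\omega)$ and $u^2+v^2=q^2(p,\omega)$, where
\begin{equation}\label{thermo}
T=\frac{\tau_s}{\eps}\Big(\frac{p_s}{p}\Big)^{1/\gamma},\qquad
q^2=\omega+(1-\omega)\tau_s^2+2\eps\int_p^{p_s}T(p',\omega)\,dp' .
\end{equation}
These functions are analytic for $p>0$, $\omega<1$, and in $(\eps,\kappa)$ up to $\eps=0$.

\subsection{Rescaled equations}
Mass and axial momentum are conserved precisely when
\begin{equation}\label{forms}
d\psi=\tau^{-1}r\,(u\,dr-v\,dx)\qquad\text{and}\qquad u\,d\psi+p\,r\,dr
\end{equation}
are closed forms. Upstream, $\psi=\sigma/2$. We use as independent variables $\sigma$ and $\vp=2\psi/\sigma$, so that the body is $\vp=0$ and the shock is $\vp=1$. Write
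\[
x=X(\sigma,\vp),\qquad m=X_\sigma,\qquad J^2=1+4\sigma m^2,\qquad v=rV .
\]
Then \eqref{forms} becomes
\begin{equation}\label{vonmises}
X_\vp=-\frac{\tau}{2V},\qquad u=2\sigma mV+\vp\tau,\qquad (p+\vp u)_\vp=(\sigma u)_\sigma .
\end{equation}
The streamline through $(\sigma,\vp)$ crossed the shock at $r^2=\vp\sigma$. Hence $\omega=\sigma W$ with $W=\cW[m]$, where
\begin{equation}\label{W}
\cW[m](\sigma,\vp)=\vp\,w(\vp\sigma),\qquad w=\frac{4m^2}{J^2}\Big|_{\vp=1}.
\end{equation}

On the axis the pressure $p_a(\vp)$ must solve $q^2(p_a,0)=\vp^2\eps^2T(p_a,0)^2$. After division by $\eps$, the implicit function theorem gives an analytic solution $p_a=1+O(\eps)$, with $p_a(1)=p_s|_{\omega=0}$. Put $\tau_a=\eps T(p_a,0)$. Differentiating in $\vp$, and using \eqref{RH}, we find
\begin{equation}\label{axis}
(p_a+\vp^2\tau_a)_\vp=\vp\tau_a,\qquad p_a(1)+\tau_a(1)=1+p_\infty .
\end{equation}
We remove the axial flow by setting $p=p_a+\sigma P$ and $u=\vp\tau_a+\sigma U$. The quotients
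\[
T_1=\frac{T-T(p_a,0)}{\sigma},\qquad G=\frac{q^2-\vp^2\eps^2T^2-\omega}{\eps\sigma}
\]
are analytic in $(\sigma,\vp,P,W,\eps,\kappa)$, including at $\sigma=0$ and $\eps=0$. At $\eps=0$,
\begin{equation}\label{eps0}
\begin{gathered}
T=\frac{1-(1-\kappa)\omega}{p},\qquad G=\frac{2pT}{\sigma}\log\frac{1-\omega}{p},\\
T_P=-\sigma T/p,\qquad G_P=-2T .
\end{gathered}
\end{equation}
By \eqref{vonmises} and \eqref{axis}, the problem takes the form
\begin{equation}\label{P}
\begin{gathered}
X_\vp=-Y,\qquad \Pi_\vp=U+(\sigma U)_\sigma,\qquad W=\cW[m],\\
X(\sigma,0)=B(\sigma),\qquad \Pi(\sigma,1)=0 .
\end{gathered}
\end{equation}
Here $P,V,U,Y$ are determined from $(m,\Pi,W)$ by the algebraic equations
\begin{equation}\label{alg}
\begin{gathered}
J^2V^2+4\eps\vp TmV=W+\eps G,\qquad U=2mV+\eps\vp T_1,\\
\Pi=P+\vp U,\qquad Y=\eps T/(2V).
\end{gathered}
\end{equation}
The first of these is $u^2+v^2=q^2$. The condition $\Pi(\sigma,1)=0$ says that $p+u=1+p_\infty$ on the shock.

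\subsection{The limiting layer}
At $\eps=0$ the solution is $X=B$, with $m_0=B'$, $J_0^2=1+4\sigma m_0^2$, and
\begin{gather*}
W_0=\vp\,w_0(\vp\sigma),\qquad U_0=\sqrt{w_0(\sigma)W_0},\\
\Pi_0=-\int_\vp^1\big(U_0+(\sigma U_0)_\sigma\big)\,d\vp',\qquad P_0=\Pi_0-\vp U_0 .
\end{gather*}
Its pressure is
\[
p_0=1+\sigma P_0=1-\omega_0-(\sqrt{\omega_0})'\int_{\vp\sigma}^{\sigma}\sqrt{\omega_0(s)}\,ds\ \ge\ p_b>0,
\]
and $p_0=p_b$ at $\vp=0$. We set
\[
\begin{gathered}
\Theta=1-(1-\kappa)\sigma W_0,\qquad T_0=\Theta/p_0,\qquad L=\mu/\sigma,\\
Z=W_0+\eps L,\qquad \varpi=(\vp+\eps)^{1/2}.
\end{gathered}
\]
By (H0), $L>0$ on $[0,\sigma_1]$. The quantity $\sqrt Z$ describes the speed of the gas, including the slow sublayer $\vp\sim\eps$.

Fix $\sigma_2$ slightly larger than $\sigma_1$, with $\mu>1$ on $[\sigma_1,\sigma_2]$. Choose a thin convex complex neighborhood $\cO$ of $[0,\sigma_2]$ on which these functions are holomorphic and bounded, and on which $w_0$, $J_0$, $p_0$, $\Theta$, $L$ have real parts bounded below by a positive constant. Then $\Rea Z\sim|Z|\sim\varpi^2$ on $\cO$. We often use $\vp,\eps\le\varpi^2$ and $\int_0^1\varpi^{-1}d\vp\le2$.

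\begin{lemma}\label{const}
After shrinking $\cO$, there is $\rho>0$ such that the following holds for small $\eps$, $\sigma\in\cO$, and
\[
\delta:=|m-m_0|+|\Pi-\Pi_0|+\varpi^{-2}|W-W_0|<\rho .
\]
Equations \eqref{alg} have a unique solution with $P-P_0$ and $J_0V/\sqrt Z-1$ small. It is holomorphic in $(\sigma,m,\Pi,W)$, smooth in $\vp$, and satisfies
\begin{equation}\label{PV}
\begin{gathered}
P=P_0+O(\delta+\eps),\qquad V=\frac{\sqrt Z}{J_0}\big(1+O(\delta+\eps)\big),\\
U=U_0+O(\varpi\delta+\eps/\varpi).
\end{gathered}
\end{equation}
As functions of $(m,\Pi,W)$,
\begin{equation}\label{derivs}
\begin{gathered}
|U|+|U_m|\lesssim\varpi,\qquad |U_\Pi|+|Y|+|Y_m|+|Y_\Pi|\lesssim\eps/\varpi,\\
|U_W|\lesssim\varpi^{-1},\qquad |Y_W|\lesssim\eps\varpi^{-3}.
\end{gathered}
\end{equation}
If $\delta=O(\eps)$, then
\begin{equation}\label{asym}
\begin{aligned}
U_m&=a_0+O(\eps\varpi),& U_\Pi&=-\beta+O(\eps\varpi),\\
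Y_m&=\sigma\beta+O(\eps\varpi),& Y_\Pi&=-\sigma c_0+O(\eps^2/\varpi),
\end{aligned}
\end{equation}
where
\begin{equation}\label{abc}
a_0=\frac{2\sqrt Z}{J_0^3},\qquad \beta=\frac{2\eps T_0m_0}{J_0\sqrt Z},\qquad
c_0=\frac{\eps J_0T_0}{2p_0\sqrt Z}\Big(1-\frac{\eps\Theta}{\sigma Z}\Big).
\end{equation}
\end{lemma}

\begin{proof}
First regard $P$ as an independent variable near $P_0$. By \eqref{eps0}, $G=L+O(\vp+\eps+\delta+|P-P_0|)$. Therefore
\[
W+\eps G=Z\big(1+O(\eps+\delta+\eps\varpi^{-2}|P-P_0|)\big).
\]
The quadratic equation in \eqref{alg} thus has exactly one root $V$ close to $\sqrt Z/J_0$ in relative terms. Its differential satisfies
\[
(2J^2V+4\eps\vp Tm)\,dV=dW+\eps\,dG-(8\sigma mV^2+4\eps\vp TV)\,dm-4\eps\vp mV\,dT,
\]
and the factor on the left is $2J^2V(1+O(\eps))$. Using $G_P=-2T+O(\eps)$, we get
\[
V_m=-\frac{4\sigma mV}{J^2}+O(\eps\varpi),\qquad V_P=-\frac{\eps T}{J^2V}+O(\eps\varpi),\qquad V_W=O(\varpi^{-1}).
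\]
Consequently, at fixed $P$,
\begin{align*}
U_m&=\frac{2V}{J^2}+O(\eps\varpi),& U_P&=-\frac{2\eps Tm}{J^2V}+O(\eps\varpi),\\
Y_m&=\frac{2\eps\sigma Tm}{J^2V}+O(\eps\varpi),&
Y_P&=-\frac{\eps\sigma T}{2pV}+\frac{\eps^2T^2}{2J^2V^3}+O(\eps^2/\varpi),
\end{align*}
and $U_W=O(\varpi^{-1})$, $Y_W=O(\eps\varpi^{-3})$.

Since $\vp U_P=O(\eps)$ and $\sqrt Z-\sqrt{W_0}=O(\eps/\varpi)$, the map $P\mapsto\Pi-\vp U$ is a contraction of a small disc about $P_0$ if $\rho$ is small. This gives \eqref{PV}. The fixed point has $P_\Pi=1+O(\eps)$, $P_m=O(\vp\varpi)$, and $P_W=O(\vp/\varpi)$. The chain rule now gives \eqref{derivs} and \eqref{asym}.
\end{proof}

\begin{lemma}\label{equiv}
A smooth real solution of \eqref{P} on $[0,\sigma_1]\times[0,1]$ with $\delta=O(\eps)$ defines a smooth solution of \eqref{euler} in the layer. It is tangent to the body and satisfies \eqref{RH} on $x=S(\sigma):=X(\sigma,1)$.
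\end{lemma}

\begin{proof}
Since $X_\vp<0$, the functions $u,V,p,\tau$ are smooth in $(x,\sigma)$, so the flow is smooth across the axis. Mass and axial momentum are conserved by \eqref{vonmises}. The entropy and the Bernoulli function depend only on $\psi$, by \eqref{thermo} and \eqref{W}. Hence $\mathbf u\cdot(\mathbf u\cdot\nabla\mathbf u+\tau\nabla p)=0$. As $v>0$ for $r>0$, the radial momentum equation follows. The body is the stream surface $\psi=0$.

At $\vp=1$ the state \eqref{RH} satisfies $u_s=2rmv_s+\tau_s$, $u_s^2+v_s^2=q^2(p_s,\omega)$, and $p_s+u_s=1+p_\infty$. So it solves \eqref{alg} with $\Pi=0$ and $W=w$. It has $P=-w_0+O(\eps)$ and $V=2m_0/J_0^2+O(\eps)$. By the uniqueness in Lemma \ref{const}, it is the boundary value of our solution. The shock is compressive because $\tau_s<1$.
\end{proof}

\section{Approximate solutions}\label{approx}

\begin{proposition}\label{app}
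On a fixed smaller convex neighborhood $\cO'$ of $[0,\sigma_2]$ there are functions $X^a,\Pi^a$, holomorphic in $\sigma$, smooth in $\vp$, real for real $\sigma$, and continuous in the parameters, with the following properties. They satisfy the boundary conditions in \eqref{P}. With $m^a=X^a_\sigma$ and $W^a=\cW[m^a]$, they have $\delta=O(\eps)$ and satisfy the differential equations in \eqref{P} up to errors $O(\eps^3)$.
\end{proposition}

\begin{proof}
Start from $(m^0,\Pi^0)=(m_0,\Pi_0)$, write $W^n=\cW[m^n]$, and define
\begin{align*}
X^{n+1}&=B-\int_0^\vp Y(m^n,\Pi^n,W^n)\,d\vp',\qquad m^{n+1}=X^{n+1}_\sigma,\\
\Pi^{n+1}&=-\int_\vp^1(2+\sigma\partial_\sigma)\,U(m^{n+1},\Pi^n,W^{n+1})\,d\vp' .
\end{align*}
We use supremum norms and shrink the convex neighborhood at each differentiation, so that Cauchy's estimate applies.

A change of size $d$ in $m$ changes $\cW[m]$ by $O(\vp d)$. By \eqref{derivs}, changes of sizes $d$ and $d'$ in $m$ and $\Pi$ therefore change $Y$ by $O(\eps(d+d')/\varpi)$ and $U$ by $O(\varpi d+\eps d'/\varpi)$. The first step moves $m$ and $\Pi$ by $O(\eps)$, by \eqref{PV} and \eqref{derivs}. Since $\int_0^1\eps\varpi^{-1}d\vp\le2\eps$, induction gives
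\[
|m^{n+1}-m^n|+|\Pi^{n+1}-\Pi^n|\lesssim\eps^{n+1},\qquad n=0,1,2 .
\]
The third iterate has the stated properties.
\end{proof}

Each step loses derivatives, so this iteration alone does not give a solution.

\section{Formulation on a complex contour}\label{contour}

The linearized equations will have principal coefficients $ha_0$ and $hc_0$, where $h$ depends on the contour. The factor $1-\eps\Theta/(\sigma Z)$ in $c_0$ is, to leading order, one minus the inverse square of the Mach number. It changes sign on the real axis, and the contour must avoid its zeros in a controlled way.

\subsection{Limiting coefficients}
Up to positive factors, $(a_0,c_0)$ has two families of limits as $\eps\to0$. The \emph{outer} family, indexed by $(\vp,\kappa)\in[0,1]^2$, is
\[
a^\out=\frac{\sqrt{w_0(\vp\sigma)}}{J_0^3},\qquad c^\out=\frac{J_0\Theta}{p_0^2\sqrt{w_0(\vp\sigma)}} .
\]
The \emph{inner} family, indexed by $t=w_0(0)\vp/\eps\in[0,\infty]$, is
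\[
a^\inn=\frac1{J_0^3}\sqrt{\frac{t+L}{t+1}},\qquad
c^\inn=\frac{J_0}{p_b^2}\sqrt{\frac{t+1}{t+L}}\,\Big(1-\frac1{\sigma(t+L)}\Big).
\]
The members with $t=\infty$ and with $\vp=0$ agree up to positive constants. Below, arguments are the branches that are continuous in the index and small for these members.

\begin{lemma}\label{args}
There is $K>0$ such that, for $\sigma$ near $[0,\sigma_2]$ with $\Ima\sigma>0$:
\begin{itemize}
\item[(a)] the arguments of $a^\inn$, $a^\out$, $c^\out$ have modulus at most $K\Ima\sigma$;
\item[(b)] $c^\inn\ne0$, and its arguments for $t\in[0,\infty]$ fill an interval of length less than $\pi$ contained in $[-K\Ima\sigma,\ \pi+K\Ima\sigma]$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions in (a) are holomorphic and positive on the real axis, uniformly in the index. This proves (a). The same applies to $t+L$ and to the factor preceding the parenthesis in $c^\inn$.

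Write $\sigma=\varrho e^{i\vt}$ and $Q=\sigma(t+L)=t\sigma+\mu$. For small $\varrho$ we have $\Ima Q>0$ and $\arg Q\ge\vt-K\Ima\sigma$. Hence $\arg(1-1/Q)\in[0,\pi-\arg Q]$, and
\[
-K\Ima\sigma\le\arg c^\inn\le\pi-\vt+2K\Ima\sigma .
\]
Since $\Ima\sigma\le\varrho\vt$, this proves (b) for small $\varrho$.

Next we claim that for each real $\sigma\in(0,\sigma_2]$ there is $\lambda\in\mathbb R$ with
\begin{equation}\label{accel}
(\sigma\partial_\sigma+\lambda)\,c^\inn>0\qquad\text{for all }t\in[0,\infty].
\end{equation}
If $\mu(\sigma)>1$, then $c^\inn>0$ and any large $\lambda$ will do. Let $\mu(\sigma)\le1$. The factor $J_0/p_b^2$ only shifts $\lambda$, so we may replace $c^\inn$ by $C=\sqrt{(t+1)\sigma}\,(Q-1)Q^{-3/2}$. Put $d=\sigma\mu'-\mu$. Then $\sigma Q_\sigma=Q+d$, and
\[
(\sigma\partial_\sigma+\lambda)C=\sqrt{(t+1)\sigma}\;Q^{-3/2}\Big[1+\lambda(Q-1)+d\,\frac{3-Q}{2Q}\Big].
\]
This tends to $\lambda$ as $t\to\infty$. We therefore need $\lambda>0$ making the bracket positive for all $Q\ge\mu$.

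If $d>0$, take $\lambda=d/2$ and check the ranges $Q\le1$, $1\le Q\le3$, and $Q\ge3$ separately. If $d\le0$, then (H2) says that $k:=1+d(3-\mu)/(2\mu)>0$. In this case $1+d(3-Q)/(2Q)\ge k$ for $Q\ge\mu$, and we take $\lambda=k/2$. This proves \eqref{accel}.

The function $\sigma^\lambda c^\inn$ is real on the real axis and has positive derivative at the given point, uniformly in $t$. So its imaginary part is positive at nearby points of the upper half-plane. There, $\arg c^\inn\in(-\lambda\vt,\pi-\lambda\vt)$. Finitely many such neighborhoods cover the rest of $[0,\sigma_2]$, and (b) follows on enlarging $K$.
\end{proof}

\subsection{Choice of the contour}

\begin{lemma}\label{domain}
There is a domain $\Omega=\{\varrho e^{i\vt}:\varrho<\varrho_\Omega(\vt)\}$, with $\varrho_\Omega$ positive, even, and analytic, such that $[0,\sigma_1]\subset\Omega\Subset\cO'$ and the following holds. Let $\Sigma_0$ be the conformal map of the unit disc onto $\Omega$ with $\Sigma_0(0)=0$ and $\Sigma_0'(0)>0$, and let $h=\Sigma_0/(\xi\Sigma_0')$. There are polynomials $F^\inn,F^\out$ such that, for $|\xi|=1$, $\sigma=\Sigma_0(\xi)$, and all members of each family $j\in\{\inn,\out\}$,
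\begin{equation}\label{phase}
|\arg h+\arg a^j-\Ima F^j|<\frac\pi2,\qquad |\arg h+\arg c^j+\Ima F^j|<\frac\pi2 .
\end{equation}
The $a^j$ and $c^j$ do not vanish there.
\end{lemma}

\begin{proof}
On the unit circle $\xi\Sigma_0'$ is an outward normal to $\partial\Omega$. Hence $\theta:=\arg h=\arctan(\varrho_\Omega'/\varrho_\Omega)$.

Fix a family and a boundary point. Let $[\alpha_-,\alpha_+]$ and $[\beta_-,\beta_+]$ be the ranges of $\arg c^j$ and $\arg a^j$. The values of $\Ima F^j$ allowed by \eqref{phase} form the intersection of two open intervals. It is nonempty precisely when both ranges have length less than $\pi$ and
\begin{equation}\label{slope}
-\pi<2\theta+\alpha_-+\beta_-,\qquad 2\theta+\alpha_++\beta_+<\pi .
\end{equation}
If this holds on all of $\partial\Omega$, the midpoint of the intersection is a continuous function on the circle. Approximating it by a trigonometric polynomial gives $F^j$.

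To construct the curve, let $g(\varrho)=e^{2K(\sigma_2-\varrho)}\log(\sigma_2/\varrho)$. This decreases from $\infty$ to $0$ on $(0,\sigma_2]$. For small $\eta>0$, define $\varrho(\vt)$ on $[0,\pi]$ by $\vt=\eta g(\varrho)$, and extend it evenly. Since $\varrho\vt=O(\eta)$, the curve lies within $O(\eta)$ of $[0,\sigma_2]$. On its upper half,
\[
\theta+\frac\pi2=\arctan(-\eta\varrho g')=\arctan\big(2K\varrho\vt+\eta e^{2K(\sigma_2-\varrho)}\big).
\]
This is $O(\eta)$ and exceeds $K\varrho\vt\ge K\Ima\sigma$. By Lemma \ref{args}, the required conditions hold on the upper half, and by conjugation on the lower half.

At the two real points of the curve, $\sigma_2$ and a small negative number, all $a^j$ and $c^j$ are positive and their arguments vanish. There \eqref{slope} allows every finite slope. At each point, then, the admissible values of $(\log\varrho)'$ form an open interval, which varies continuously with the point and contains both one-sided derivatives. A Fej\'er mean of $\log\varrho$ of high order therefore satisfies the same conditions. We take it as $\log\varrho_\Omega$.
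\end{proof}

Since $\partial\Omega$ is analytic, $\Sigma_0$ extends conformally to a larger disc, with image in $\cO'$. From now on $\Omega$ is fixed, independently of $\eps$ and $\kappa$.

The two families need different multipliers. We pass from one to the other slowly, using the separation of their scales. Let $\chi(\vp)$ equal $1$ for $\vp\le\eps^{2/3}$, equal $0$ for $\vp\ge\eps^{1/3}$, and be affine in $\log\vp$ in between. Put
\[
f=\exp\big(\chi F^\inn+(1-\chi)F^\out\big).
\]

\begin{lemma}\label{coercive}
For small $\eps$, $|\xi|=1$, and $\sigma=\Sigma_0(\xi)$,
\[
\Rea(ha_0/f)\gtrsim\varpi,\qquad \Rea(fhc_0)\gtrsim\eps/\varpi .
\]
\end{lemma}

\begin{proof}
For $\vp\le\eps^{1/3}$ we have $Z=\eps(t+L)(1+o(1))$, $\Theta=1+o(1)$, and $p_0=p_b+o(1)$. So $a_0/\varpi$ and $\varpi c_0/\eps$ equal $a^\inn+o(1)$ and $c^\inn+o(1)$, up to positive factors of order one. For $\vp\ge\eps^{2/3}$ we have $Z=W_0(1+o(1))$, and the same holds with the outer family.

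In the overlap, both descriptions reduce to the common member $t=\infty$, $\vp=0$. For that member \eqref{phase} holds with both $F^\inn$ and $F^\out$, hence with their convex combinations. Finally, the inequalities \eqref{phase} are uniform by compactness.
\end{proof}

\subsection{The transformed equations}
The surfaces $r=\text{const}$ cross the layer obliquely. This is the source of the terms $\beta$ in \eqref{asym}, which are not negligible in the sublayer. We remove them by moving the contour slightly with $\vp$:
\begin{equation}\label{tilt}
\sigma=\Sigma(\xi,\vp):=\Sigma_0(\xi)\Big(1-\int_\vp^1\beta(\Sigma_0(\xi),\vp')\,d\vp'\Big).
\end{equation}
Then $\Sigma_\vp=\Sigma_0\beta$ and $\Sigma=\Sigma_0(1+O(\eps(1-\vp)))$, on a fixed disc of radius greater than one. In the variables $(\xi,\vp)$, problem \eqref{P} becomes
\begin{equation}\label{T}
\begin{aligned}
(\Sigma_\xi m)_\vp&=(\Sigma_\vp m-Y)_\xi,& m|_{\vp=0}&=B'(\Sigma),\\
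(\Sigma_\xi\Pi)_\vp&=(\Sigma_\vp\Pi+\Sigma U)_\xi+\Sigma_\xi U,& \Pi|_{\vp=1}&=0 .
\end{aligned}
\end{equation}
Here
\[
W=\vp\,(w\circ\zeta_\vp),\qquad \zeta_\vp(\xi)=\Sigma_0^{-1}\big(\vp\Sigma(\xi,\vp)\big),\qquad w=(4m^2/J^2)|_{\vp=1}.
\]
We recover $X$ from $X=B(\Sigma(\xi,0))+\int_0^\vp(\Sigma_\vp m-Y)\,d\vp'$. The first line of \eqref{T} gives $X_\xi=\Sigma_\xi m$.

For $g=\sum g_n\xi^n$ on the unit circle, let $\|g\|_k^2=\sum(1+|n|)^{2k}|g_n|^2$. Let $\cH^k$ be the space of such $g$ with finite norm and $g_n=0$ for $n<0$. Its elements are holomorphic in the disc.

\begin{lemma}\label{comp}
The map $\zeta_\vp$ sends the closed unit disc into itself. For holomorphic $g$ and $k=0,1,2$,
\[
\int_0^1\|g\circ\zeta_\vp\|_k^2\,d\vp\lesssim\|g\|_{k-1/2}^2,\qquad
\sup_\vp\|g\circ\zeta_\vp\|_1\lesssim\|g\|_1 .
\]
\end{lemma}

\begin{proof}
The gauge $|\sigma|/\varrho_\Omega(\arg\sigma)$ of $\Omega$ is Lipschitz and homogeneous. At $\vp\Sigma$ it is at most $\vp(1+C\eps(1-\vp))\le1-\frac12(1-\vp)$. Hence $|\zeta_\vp|\le r_\vp:=1-c(1-\vp)$ for some $c\in(0,1)$. Also $\zeta_\vp(0)=0$, and the $\xi$-derivatives of $\zeta_\vp$ are uniformly bounded.

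Littlewood's subordination theorem \cite[Theorem 1.7]{Du} states that composition with a holomorphic self-map of the disc fixing $0$ does not increase $\|\cdot\|_0$. So $\|g\circ\zeta_\vp\|_0\le\|g(r_\vp\,\cdot)\|_0$. Apply this to $g,g',g''$, and use the chain rule and $\int_0^1r_\vp^{2n}\,d\vp\lesssim(n+1)^{-1}$.
\end{proof}

\section{Uniform bounds for the linearized problem}\label{bounds}

Put $m=m^a+y/\Sigma_\xi$ and $\Pi=\Pi^a+z/\Sigma_\xi$, and let $A=1+\xi\partial_\xi$. For holomorphic $g$ we have $g_\xi=A(g/\xi)$. The linearization of \eqref{T} about the approximate solution, with sources $g_1,g_2$, is
\begin{equation}\label{lin}
\begin{aligned}
y_\vp&=A(cz+b_1y+d_1\dot W)+g_1,\\
z_\vp&=A(ay+b_2z+d_2\dot W)+U_my+U_\Pi z+\Sigma_\xi U_W\dot W+g_2 .
\end{aligned}
\end{equation}
Here $\dot W=\vp\,(\ell\,y|_{\vp=1})\circ\zeta_\vp$, with $\ell$ holomorphic and bounded on a larger disc. By \eqref{derivs}, \eqref{asym}, and \eqref{tilt}, the coefficients are
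\begin{equation}\label{coef}
\begin{aligned}
a&=\frac{\Sigma U_m}{\xi\Sigma_\xi}=ha_0+O(\eps\varpi),&
c&=-\frac{Y_\Pi}{\xi\Sigma_\xi}=hc_0+O(\eps^2/\varpi),\\
b_1&=\frac{\Sigma_\vp-Y_m}{\xi\Sigma_\xi}=O(\eps),&
b_2&=\frac{\Sigma_\vp+\Sigma U_\Pi}{\xi\Sigma_\xi}=O(\eps),\\
d_1&=-Y_W/\xi=O(\eps\varpi^{-3}),& d_2&=\Sigma U_W/\xi=O(\varpi^{-1}),
\end{aligned}
\end{equation}
with $a_0,c_0$ evaluated at $\Sigma_0(\xi)$. These bounds hold on a fixed annulus about the unit circle. They therefore hold on the circle for the $\xi$-derivatives as well. The right-hand sides of \eqref{lin} are holomorphic in the disc when $y,z,g_1,g_2$ are.

Define
\begin{align*}
\cX&=\big\{(y,z):\ y,z\in L^2(0,1;\cH^2)\cap H^1(0,1;\cH^1),\ \ y|_{\vp=0}=0,\ z|_{\vp=1}=0\big\},\\
\cY&=L^2(0,1;\cH^1)^2 .
\end{align*}
The components of an element of $\cX$ lie in $C([0,1];\cH^{3/2})$. Let $\cL:\cX\to\cY$ be the map $(y,z)\mapsto(g_1,g_2)$ defined by \eqref{lin}. The following is the main estimate of the paper.

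\begin{proposition}\label{inverse}
For small $\eps$, the operator $\cL$ is invertible, and $\|\cL^{-1}\|\lesssim\eps^{-1}$.
\end{proposition}

\begin{proof}
The proof has four steps.

\medskip
\noindent{\bf 1. Preparation.}
Put $z=f\tilde z$. Then
\begin{equation}\label{lin2}
\begin{aligned}
y_\vp&=A\big(fc\,\tilde z+b_1y+d_1\dot W\big)+g_1,\\
\tilde z_\vp&=A\big(f^{-1}ay+b_2\tilde z+f^{-1}d_2\dot W\big)+N-f^{-1}f_\vp\tilde z+f^{-1}g_2 .
\end{aligned}
\end{equation}
The term $N$ collects the undifferentiated terms of \eqref{lin} and the commutator of $A$ with $f^{-1}$. For $k=0,1,2$,
\[
\|N\|_k\lesssim\varpi\|y\|_k+\eps\varpi^{-1}\|\tilde z\|_k+\varpi^{-1}\|\dot W\|_k .
\]
By Lemma \ref{coercive} and \eqref{coef}, on the unit circle
\begin{equation}\label{pos}
\Rea(f^{-1}a)\gtrsim\varpi,\qquad\Rea(fc)\gtrsim\eps/\varpi .
\end{equation}
With all integrals over $\vp\in(0,1)$, set
\begin{align*}
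\cE_k&=\int\Big(\varpi\|y\|_k^2+\frac\eps\varpi\|\tilde z\|_k^2\Big),&
\cF_k&=\int\frac\varpi\eps\|y_\vp\|_{k-1}^2,\\
\cG_k&=\int\Big(\frac\varpi\eps\|g_1\|_{k-1}^2+\frac1\varpi\|g_2\|_{k-1}^2\Big),&
\cS_k&=\int\varpi^{-3}\|\dot W\|_k^2 .
\end{align*}
We first prove $\cE_k\lesssim\cG_k$ for $k=0,1,2$, assuming enough regularity in $\xi$.

\medskip
\noindent{\bf 2. The entropy term.}
The first equation of \eqref{lin2} gives
\begin{equation}\label{F}
\cF_k\lesssim\cE_k+\cS_k+\cG_k .
\end{equation}
Since $y=0$ on the body, Hardy's inequality gives
\begin{equation}\label{hardy}
\int\vp^{-3/2}\|y\|_{k-1}^2\le16\int\vp^{1/2}\|y_\vp\|_{k-1}^2\le16\,\eps\,\cF_k .
\end{equation}
Integrating $\partial_\vp(\vp\|y\|^2_{k-1/2})$, and using $\varpi^{-1}\le\vp^{-3/2}$ and $\vp^2/\varpi\le\varpi$, we bound the trace on the shock:
\[
\big\|y|_{\vp=1}\big\|_{k-1/2}^2\le\int\|y\|_k\big(\|y\|_{k-1}+2\vp\|y_\vp\|_{k-1}\big)\lesssim(\eps\,\cE_k\cF_k)^{1/2}.
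\]
Since $\vp^2\varpi^{-3}\lesssim1$, Lemma \ref{comp} yields $\cS_k\lesssim(\eps\,\cE_k\cF_k)^{1/2}$. Combined with \eqref{F}, this gives, for small $\eps$,
\begin{equation}\label{FS}
\cF_k\lesssim\cE_k+\cG_k,\qquad \cS_k\lesssim\eps^{1/2}(\cE_k+\cG_k).
\end{equation}

\medskip
\noindent{\bf 3. The energy identity.}
Let $\langle g,g'\rangle_k=\sum_{n\ge0}(n+1)^{2k}g_n\overline{g'_n}$. The quantity $\Rea\langle A^{-1}y,\tilde z\rangle_k$ vanishes at $\vp=0$ and at $\vp=1$. Integrating its derivative, we obtain
\begin{equation}\label{identity}
\begin{aligned}
0=\Rea\int\Big[&\big\langle fc\,\tilde z+b_1y+d_1\dot W+A^{-1}g_1,\ \tilde z\big\rangle_k\\
&+\big\langle y,\ f^{-1}ay+b_2\tilde z+f^{-1}d_2\dot W+A^{-1}(f^{-1}g_2)\big\rangle_k\\
&+\big\langle A^{-1}y,\ N-f^{-1}f_\vp\tilde z\big\rangle_k\Big].
\end{aligned}
\end{equation}
We estimate the terms in turn.

By \eqref{pos}, the terms with $fc$ and $f^{-1}a$ are together at least $c_1\cE_k-C(\cE_k\cE_{k-1})^{1/2}$, with $c_1>0$. The error comes from commuting $A^k$ with the coefficients and is absent for $k=0$; accordingly we set $\cE_{-1}=0$.

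The terms with $b_1,b_2$ are $O(\eps^{1/2}\cE_k)$. Those with $d_1,d_2,g_1,g_2$ are $O(\cE_k^{1/2}(\cS_k+\cG_k)^{1/2})$. By \eqref{hardy}, the term with $N$ is $O((\eps\cF_k)^{1/2}(\cE_k+\cS_k)^{1/2})$.

Finally, $f_\vp$ is supported in $I=[\eps^{2/3},\eps^{1/3}]$, where $\varpi\sim\vp^{1/2}$. There $f_\vp$ and its $\xi$-derivatives are $O(1/(\vp|\log\eps|))$. By \eqref{hardy}, the last term of \eqref{identity} is at most
\[
\frac{C}{|\log\eps|}\Big(\int\vp^{-3/2}\|y\|_{k-1}^2\Big)^{1/2}\Big(\int_I\vp^{-1/2}\|\tilde z\|_k^2\Big)^{1/2}
\lesssim\frac{(\cF_k\cE_k)^{1/2}}{|\log\eps|}.
\]

Using \eqref{FS} and taking $\eps$ small, we conclude that $\cE_k\lesssim\cE_{k-1}+\cG_k$. By induction, $\cE_k\lesssim\cG_k$ for $k=0,1,2$. The case $k=0$ is valid for every element of $\cX$, so $\cL$ is injective.

\medskip
\noindent{\bf 4. Solvability.}
Seek $y,\tilde z$ as polynomials of degree at most $n$ in $\xi$, and project the right-hand sides of \eqref{lin2} orthogonally onto such polynomials. The projection commutes with $A$, so Steps 2 and 3 apply with constants independent of $n$.

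The projected problem is a linear ODE in $\vp$ that involves the value $y|_{\vp=1}$. Regard this value and $\tilde z|_{\vp=0}$ as unknowns. Consistency of the former and the condition $\tilde z|_{\vp=1}=0$ form a square linear system. It is injective by Step 3, hence solvable.

For fixed $\eps$ the solutions are bounded in $\cX$, and a weak limit as $n\to\infty$ solves \eqref{lin2}. Since $\eps^{1/2}\le\varpi\le2$,
\[
\int\big(\|y\|_2^2+\|z\|_2^2\big)\lesssim\eps^{-1}\cE_2\lesssim\eps^{-1}\cG_2\lesssim\eps^{-2}\|(g_1,g_2)\|_{\cY}^2 .
\]
The same bound for $\int(\|y_\vp\|_1^2+\|z_\vp\|_1^2)$ follows from \eqref{lin} and \eqref{FS}.
\end{proof}

\section{Existence of the shock layer}\label{exist}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi(y,z)$ be the difference between the two sides of the differential equations \eqref{T}, at $m=m^a+y/\Sigma_\xi$ and $\Pi=\Pi^a+z/\Sigma_\xi$. The boundary conditions hold for all $(y,z)\in\cX$. We claim that $\Phi$ is analytic and uniformly bounded from a fixed ball of $\cX$ into $\cY$.

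The space $\cA=L^2(0,1;\cH^2)\cap L^\infty(0,1;\cH^1)$ is a Banach algebra, since
\[
\|gg'\|_2\lesssim\|g\|_1\|g'\|_2+\|g\|_2\|g'\|_1 .
\]
The increments $m-m^a$ and $\Pi-\Pi^a$ are bounded linear maps $\cX\to\cA$. The increment of $w$ is an analytic function of $y|_{\vp=1}$ in the algebra $\cH^{3/2}$. By Lemma \ref{comp} and $\vp\le\varpi^2$, the quantity $\varpi^{-2}(W-W^a)$ is then analytic and uniformly bounded from a ball of $\cX$ to $\cA$.

By Lemma \ref{const}, $U$ and $Y$ are power series in these three increments. Their coefficients of order $n$ are holomorphic in $\xi$ on a larger disc and bounded by $C^{n+1}$. So $U$ and $Y$ are analytic and bounded with values in $\cA$. This proves the claim. By Cauchy's estimate, $D^2\Phi$ is uniformly bounded on a smaller ball.

We have $D\Phi(0)=\cL$, and $\|\Phi(0)\|_{\cY}\lesssim\eps^3$ by Proposition \ref{app}. By Proposition \ref{inverse}, the map
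\[
(y,z)\mapsto(y,z)-\cL^{-1}\Phi(y,z)
\]
is a contraction of the closed ball of radius $\eps^{3/2}$ in $\cX$, with constant $O(\eps^{1/2})$. Hence $\Phi$ has exactly one zero in this ball, and its norm is $O(\eps^2)$. The problem is invariant under $g(\xi)\mapsto\overline{g(\bar\xi)}$, so the solution is real for real $\xi$. It has $\delta=O(\eps)$.

The solution is continuous in $\vp$ with values in the holomorphic functions on the disc. By \eqref{T} and induction, it is $C^\infty$ in $\vp\in[0,1]$ on every smaller disc. For small $\eps$ we can invert \eqref{tilt} on a fixed complex neighborhood of $[0,\sigma_1]$. This gives a solution of \eqref{P}, and Lemma \ref{equiv} gives the required flow.

Since $v=rV$ with $V>0$, and $u=\vp\tau_a$ on the axis, the nose is the only stagnation point. The rest of (i) is Lemma \ref{sonic} below.

By \eqref{PV}, $p=p_0+O(\eps)$ throughout the layer. On the axis, $J_0=T_0=1$ and $Z=R^{-2}(\vp+8\eps/3)$. Therefore
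\[
B(0)-S(0)=\int_0^1Y\,d\vp=\eps R\,(1+O(\eps))\int_0^1\frac{d\vp}{2\sqrt{\vp+8\eps/3}},
\]
which proves (ii).

For (iii), let the parameters converge to a value with $0<\eps\le\eps_0$. The solutions are bounded in $\cX$. Any weakly convergent subsequence converges in $C([0,1];\cH^1)$, and its limit is a zero of the limiting $\Phi$ in the ball of radius $\eps^{3/2}$. By uniqueness the whole sequence converges, uniformly in $(\sigma,\vp)$.
\end{proof}

\appendix

\section{The Mach number and the sonic line}\label{mach}

\begin{lemma}\label{sonic}
Let $\mathcal M^2=q^2/(\gamma p\tau)$. For each $\vp\in[0,1]$, the function $\mathcal M^2-1$ has exactly one zero $\sigma_\sharp(\vp)$ in $[0,\sigma_1]$, and changes sign there from negative to positive. The function $\sigma_\sharp$ is smooth, with $\sigma_\sharp(0)=\sigma_*+O(\eps)$ and $\sigma_\sharp(1)=\eps R^2+O(\eps^2)$.
\end{lemma}

\begin{proof}
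We have $q^2=\sigma(W+\eps G)+\vp^2\eps^2T^2$, $W+\eps G=Z(1+O(\eps))$, and $\gamma p\tau=\eps\Theta(1+O(\eps))$. Hence
\begin{equation}\label{M}
\mathcal M^2=\frac{\omega_0(\vp\sigma)/\eps+\mu(\sigma)}{\Theta}\,(1+O(\eps))+O(\eps).
\end{equation}
The errors are holomorphic near $[0,\sigma_1]$, so they may be differentiated in $\sigma$. Since $\Theta\le1$, we have $\mathcal M<1$ at $\sigma=0$ and $\mathcal M>1$ at $\sigma=\sigma_1$.

At a sonic point, \eqref{M} forces $\vp\sigma=O(\eps)$. Then $\Theta=1+O(\eps)$, $\sigma\Theta_\sigma=O(\eps)$, and
\[
\frac{\omega_0(\vp\sigma)}\eps+\mu=1+O(\eps),\qquad
\sigma\partial_\sigma\mathcal M^2=\frac{\omega_0(\vp\sigma)}\eps+\sigma\mu'+O(\eps).
\]
In particular $\sigma\le\sigma_*+O(\eps)$, where $\sigma\mu'\gtrsim\mu$. So $\partial_\sigma\mathcal M^2>0$ at every sonic point. This gives uniqueness and, by the implicit function theorem, smoothness. The endpoint values follow from \eqref{M} and $w_0(0)=R^{-2}$.
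\end{proof}

\section{Ellipsoids and paraboloids}\label{examples}

\begin{proof}[Proof of Corollary \ref{conics}]
Up to scaling, these bodies are $r^2=2x-(1-k)x^2$ with $k\le1$. The sphere is $k=0$ and the paraboloid is $k=1$. One finds $\omega_0=\sigma/(1+k\sigma)$, so (H0) holds ahead of the equator. Write
\[
1-p_b=\omega_0+E,\qquad E=(\sqrt{\omega_0})'\int_0^\sigma\sqrt{\omega_0},
\]
and let
\[
D=\sigma\partial_\sigma,\qquad n=D\log\omega_0=1-k\omega_0,\qquad n_*=\min\{1,n\}.
\]
Since $D\log\omega_0\ge n_*(\sigma)$ on $(0,\sigma]$, we have $D\log\int_0^\sigma\sqrt{\omega_0}\ge1+n_*/2$. Also $D\log(\sqrt{\omega_0})'=\frac32n-2$. Thus $D\log E\ge2n_*-1$.

We claim that $n_*\ge\frac23$ wherever $\mu\le1$. This is clear for $k\le0$. For $0<k\le1$, the inequality $\omega_0(s)\ge(s/\sigma)\,\omega_0(\sigma)$ gives $E\ge n\omega_0/3$. Hence $1-p_b\ge\omega_0(4-\omega_0)/3$. If $\omega_0\ge\frac13$, this is at least $\frac{11}{27}>1-e^{-1/2}$, so that $\mu>1$. This proves the claim.

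Wherever $0<\mu\le1$, we therefore have $D(1-p_b)\ge\frac13(1-p_b)$, and
\[
\sigma\mu'\ge\frac23\,\frac{1-p_b}{p_b}\ge\frac\mu3>\frac{\mu(1-\mu)}{3-\mu}.
\]
This is (H2).

For an ellipsoid, $\omega_0\to1$ at the equator, so $p_b$ vanishes before it. For the paraboloid, $E\le\sigma/(2(1+\sigma)^2)$, so $0<p_b\le1/(1+\sigma)$ for all $\sigma$. In both cases $\sigma_*$ exists, and (H1) holds for every $\sigma_1$ between $\sigma_*$ and the first zero of $p_b$, if there is one. For the unit sphere $p_b=1-\frac43\sigma$. This vanishes at $\sigma=\sin^260^\circ$, and $\sigma_*=\frac34(1-e^{-1/2})\approx\sin^232.9^\circ$.
\end{proof}

\end{document}
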